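\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{Lem}[thm]{Lemma}
\newtheorem{Cor}[thm]{Corollary}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\un}{\mathbf{1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\numberwithin{equation}{section}

\title[Spectral inequalities for sub-Laplacians]{Spectral inequalities for analytic sub-Laplacians and null-controllability with moving control supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lebeau-Robbiano spectral inequality for H\"ormander sums of squares with analytic coefficients. If the brackets of length at most $k$ span the tangent bundle, then functions with spectrum in $[0,\lambda]$ are observed with the constant $\exp(C(1+\lambda^{k/2}))$, and the exponent $k/2$ cannot be lowered. The inequality holds from every non-empty open subset of a compact manifold, and from every equidistributed subset of a connected Lie group. For contact structures, nilpotent groups of step two and almost-Riemannian structures, it holds from every thick measurable set. It follows that the equation $\partial_t f+L^\gamma f=\un_{\omega(t)}u$ is null-controllable in any time when $\gamma>k/2$. In step two, we also obtain a H\"older estimate at any single time for the subelliptic heat equation.
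\end{abstract}

\maketitle

\section{Introduction}

This article deals with the parabolic equations
\begin{equation}\label{syst}
\left\lbrace \begin{array}{ll}
(\partial_t + L^\gamma)f(t,x)=\un_{\omega(t)}(x)u(t,x), \quad & x \in M,\ t>0, \\
f|_{t=0}=f_0 \in L^2(M), &
\end{array}\right.
\end{equation}
where $\gamma>0$ and $L=X_1^*X_1+\dots+X_r^*X_r$ is a sub-Laplacian on a manifold $M$. The brackets of length at most $k$ of the vector fields $X_i$ are assumed to span $TM$.

\begin{Def}[Null-controllability from a moving support]
A family $(\omega(t))_{t\in[0,T]}$ of subsets of $M$ is a moving control support when $\{(t,x):x\in\omega(t)\}$ is measurable. Equation \eqref{syst} is null-controllable on $[0,T]$ when each $f_0$ is driven to $f(T)=0$ by some $u\in L^2((0,T)\times M)$. The control cost is the least $C_T$ for which one can always take $\|u\|_{L^2}\le C_T\|f_0\|_{L^2}$.
\end{Def}

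Let $\E_\lambda$ be the range of the spectral projection $\un_{[0,\lambda]}(L)$. The method of Lebeau and Robbiano \cite{LR} reduces null-controllability to a spectral inequality. For a sub-Laplacian, its natural form is
\begin{equation}\label{SI}
\forall \lambda\ge0,\ \forall f\in\E_\lambda,\quad \|f\|_{L^2(M)}\le e^{C(1+\lambda^{k/2})}\|f\|_{L^2(\omega)}.
\end{equation}
The elliptic case $k=1$ is well understood. The inequality holds from open subsets of compact manifolds \cite{JL,LR}, from sets of positive measure \cite{AEWZ,BM}, and from thick subsets of $\rr^d$ \cite{Kov} or of manifolds with bounded sectional curvature \cite{DLR}.

For $k\ge2$, the closest earlier work is the memoir of Laurent and L\'eautaud \cite{LL22}. On compact analytic manifolds, they prove \eqref{SI} when $\omega$ is open and $f$ is a \emph{single eigenfunction}. They also estimate sums of eigenfunctions, provided that the associated solution of the wave or heat equation is observed during an interval of time. To our knowledge, the inequality \eqref{SI} itself has remained open, except for models with enough symmetry to be reduced to elliptic operators. The main examples are the Baouendi-Grushin operators, treated by Alphonse and Seelmann \cite{AS1,AS2}; see \cite{HWY,JW} for related controllability results. On stratified groups, the sampling theorem of Pesenson \cite{Pes} requires sets that are dense at the scale $\lambda^{-1/2}$.

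The elliptic proofs apply a three-ball inequality to $\partial_s^2-L$. The two usual sources of such an inequality are lost when $k\ge2$. Unique continuation can be destroyed by a smooth potential \cite{Bah}, which rules out standard Carleman estimates. Moreover, $\partial_s^2-L$ is not analytic hypoelliptic, already for the Grushin operator \cite{BG}.

We prove \eqref{SI} for all analytic sub-Laplacians on compact manifolds and on Lie groups. Our frequency splitting resembles that of Beauchard, Egidi and Pravda-Starov \cite{BEP}, who study hypoelliptic quadratic equations on $\rr^d$. They split functions with the Euclidean frequency cutoffs
\begin{equation}\label{cutoff}
\widehat{\pi_N f}=\un_{[-N,N]^d}\widehat f,
\end{equation}
although these do not commute with the operator. The low frequencies are observed at the cost $e^{CN}$, and hypoelliptic smoothing disposes of the remainder. A splitting of this kind is also used for the wave equation in \cite{LL22}. In \cite{BEP}, the remainder decays faster than exponentially and absorbs the factor $e^{CN}$. Subellipticity only gives the bound $N^{-1/k}\lambda^{1/2}$. We therefore need a low-frequency estimate in which the remainder does not appear at all. This estimate is Proposition~\ref{Prop:low}, and the choice $N\simeq\lambda^{k/2}$ then gives \eqref{SI}.

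\subsection{Spectral inequalities for sub-Laplacians}

\subsubsection{Analytic sub-Laplacians}\label{setting}
The following assumptions are in force in the whole article. The manifold $M$ is real-analytic, connected, without boundary and of dimension $d$. It carries a positive analytic density $m$ and real analytic vector fields $X_1,\dots,X_r$. The \emph{step} at $x$ is the least $j$ such that the brackets $X_J$ of length $|J|\le j$ span $T_xM$. We assume that:
\begin{itemize}
\item the step is at most $k$ at every point;
\item there are a compact set $K_0\subset M$ and a group $\Gamma$ of analytic diffeomorphisms such that $\Gamma K_0=M$, where each element of $\Gamma$ preserves the fields $X_i$ and multiplies $m$ by a constant.
\end{itemize}
The second assumption holds with the trivial group when $M$ is compact. It also holds on any connected Lie group, with left-invariant fields, a right Haar measure and the group of left translations.

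Adjoints are taken in $L^2(M,m)$, whose norm is written $\|\cdot\|$, and $\|\cdot\|_A$ is the norm of $L^2(A,m)$. The operator $L$ is the Friedrichs extension of $\sum X_i^*X_i$ from $C_c^\infty(M)$, so that $\|\sqrt Lf\|^2=\sum\|X_if\|^2$. The cometric $\sum_{|J|\le k}\langle\xi,X_J\rangle^2$ defines a Riemannian metric, which is $\Gamma$-invariant and hence complete. Its balls are denoted by $B(x,R)$.

\begin{Def}[Equidistributed sets and thick sets]
Let $\rho,\delta,R>0$. A measurable set $\omega\subset M$ is $(\rho,R)$-equidistributed if
$$\forall x\in M,\ \exists y\in B(x,R),\quad B(y,\rho)\subset\omega.$$
It is $(\delta,R)$-thick if
$$\forall x\in M,\quad m(\omega\cap B(x,R))\ge\delta\, m(B(x,R)).$$
\end{Def}

Equidistributed sets are thick. On a compact manifold, the equidistributed sets are those with non-empty interior, and the thick sets are those with positive measure.

\subsubsection{Observation from equidistributed sets}
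Our main result reads as follows.

\begin{thm}\label{thm:main}
Let $\rho,R>0$. There exists $C>0$ such that the following holds for every $(\rho,R)$-equidistributed set $\omega$.
\begin{enumerate}
\item[$(i)$] \emph{\textbf{(Spectral inequality).}} The estimate \eqref{SI} holds.
\item[$(ii)$] \emph{\textbf{(Interpolation inequality).}} More generally, if $f$ lies in the domain of $e^{\sqrt L}$ and $\|f\|=1$, then
\begin{equation}\label{master}
\|f\|_\omega\ge\exp\Big(-C\big(1+\log\|e^{\sqrt L}f\|+\|\sqrt Lf\|^k\big)\Big).
\end{equation}
\end{enumerate}
If $M$ is compact and $\omega\ne M$ is open and non-empty, then $k$ may be replaced in both assertions by the largest step on $M\setminus\omega$, with $C$ depending on $\omega$.
\end{thm}

For every $k\ge 2$, the exponent $k/2$ is attained by the example of Section~\ref{sec:grushin}. The proof of Theorem~\ref{thm:main} is local. It uses neither Carleman estimates nor the results of \cite{LL22}. Since it proceeds by contradiction, it does not give the value of $C$.

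Assertion $(ii)$ has the following consequence for the heat equation.

\begin{Cor}\label{cor:heat}
Assume that $k=2$ and that $\omega$ is equidistributed. There exists $C>0$ such that, for all $0<T\le1$ and $f\in L^2(M)$,
$$\|e^{-TL}f\|\le e\,\|e^{-TL}f\|_\omega^{\theta}\,\|f\|^{1-\theta},\qquad \theta=\frac{T}{T+C}.$$
\end{Cor}

A H\"older estimate for $k=2$ is proved in \cite{LL22} on compact manifolds, in large time and with an observation integrated in time. Corollary~\ref{cor:heat} removes these three restrictions. In contrast, null-controllability of step-two heat equations may require a minimal time \cite{BC,BCG} or fail in every time \cite{Koe}.

\subsubsection{Observation from thick sets}
We can observe from merely measurable sets under either of the following conditions.
\begin{itemize}
\item[(H1)] There are $\Gamma$-invariant real analytic vector fields $Z_1,\dots,Z_{r'}$ which span $TM$ together with the $X_i$, and $\Gamma$-invariant analytic functions $c_{li}^j$, such that $[Z_l,X_i]=\sum_jc_{li}^jX_j$.
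\item[(H2)] The fields $X_1,\dots,X_r$ span $T_xM$ for at least one $x\in M$.
\end{itemize}
Condition (H1) does not require the $Z_l$ to commute with $L$. It holds for all contact structures and all nilpotent groups of step two, see Section~\ref{sec:ex}. Condition (H2) is the almost-Riemannian case.

\begin{thm}\label{thm:thick}
Assume \emph{(H1)} or \emph{(H2)}, and let $\delta,R>0$. There exists $C>0$ such that \eqref{SI} holds for every $(\delta,R)$-thick set $\omega$.
\end{thm}

We do not know whether Theorem~\ref{thm:thick} is true without (H1) and (H2).

\subsection{Geometric conditions for null-controllability}

\begin{thm}\label{thm:control}
Let $T>0$, $\gamma>k/2$, and let $(\omega(t))_{t\in[0,T]}$ be a moving control support.
\begin{enumerate}
\item[$(i)$] \emph{\textbf{(Sufficient condition).}} Let $E\subset[0,T]$ have positive measure. Assume that $\omega(t)$ is $(\rho,R)$-equidistributed for all $t\in E$, or that \emph{(H1)} or \emph{(H2)} holds and $\omega(t)$ is $(\delta,R)$-thick for all $t\in E$. Then \eqref{syst} is null-controllable on $[0,T]$. If $E=[0,T]$ and $T$ is small, the control cost is at most $\exp(CT^{-\frac{k}{2\gamma-k}})$.
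\item[$(ii)$] \emph{\textbf{(Necessary condition).}} If \eqref{syst} is null-controllable on $[0,T]$, then
\begin{equation}\label{integral}
\exists \delta,R>0,\ \forall x\in M,\quad\int_0^Tm\big(\omega(t)\cap B(x,R)\big)\,dt\ge\delta\, m(B(x,R)).
\end{equation}
\item[$(iii)$] Assume \emph{(H1)} or \emph{(H2)}. A fixed set $\omega$ gives null-controllability if and only if it is thick. When $M$ is compact, a moving support gives null-controllability if and only if $\int_0^Tm(\omega(t))\,dt>0$.
\end{enumerate}
\end{thm}

Condition \eqref{integral} is the integral thickness condition of \cite{BEP}. The threshold $\gamma>k/2$ is sharp, as shown in Sections~\ref{sec:grushin} and~\ref{sec:heis}.

\subsection{Outline}
Examples and Corollary~\ref{cor:heat} are treated in Section~\ref{sec:ex}. Section~\ref{sec:holm} contains the main tool, a Holmgren theorem for sequences of solutions. Theorems~\ref{thm:main}, \ref{thm:thick} and~\ref{thm:control} are proved in Sections~\ref{sec:main}, \ref{sec:thick} and~\ref{sec:control}. The results quoted from the literature are stated in the appendix (Section~\ref{appendix}). The letter $C$ denotes constants which may change from line to line.

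\section{Some study cases of sub-Laplacians}\label{sec:ex}

By duality, \eqref{syst} is null-controllable on $[0,T]$ with cost at most $C_T$ if and only if
\begin{equation}\label{obs}
\forall f\in L^2(M),\quad\|e^{-TL^\gamma}f\|^2\le C_T^2\int_0^T\|e^{-tL^\gamma}f\|^2_{\omega(T-t)}\,dt.
\end{equation}

\subsection{Grushin operators and optimality of the exponents}\label{sec:grushin}
We recall an example of the type used in \cite{BCG,LL22}. Let $k\ge2$, $M=(\rr/2\pi\mathbb Z)^2$, and
$$X_1=\partial_x,\qquad X_2=(\sin x)^{k-1}\partial_y,\qquad\omega=\{|\sin x|>1/2\}.$$
Both (H1) and (H2) hold. Let $\varphi_n$ be a real ground state of $-\partial_x^2+n^2(\sin x)^{2k-2}$. A trial function of width $n^{-1/k}$ shows that its eigenvalue satisfies $0<\lambda_n\le Cn^{2/k}$. With $c=4^{1-k}/2$ and $\psi=c(|\sin x|-1/4)_+$, Agmon's identity gives
$$\int\big(n^2(\sin x)^{2k-2}-n^2\psi'^2-\lambda_n\big)e^{2n\psi}\varphi_n^2\,dx=-\int|(e^{n\psi}\varphi_n)'|^2dx\le0.$$
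For large $n$, the factor in parentheses is at least $\lambda_n$ where $\psi>0$, and at least $-\lambda_n$ elsewhere. Hence the eigenfunction $f_n=\varphi_n(x)e^{iny}$ of $L$ satisfies $\|f_n\|_\omega\le e^{-cn/4}\|f_n\|$.

Thus $\lambda^{k/2}$ cannot be replaced by $o(\lambda^{k/2})$ in \eqref{SI}. Moreover, \eqref{obs} would give $e^{-2T\lambda_n^\gamma}\le C_T^2Te^{-cn/2}$ for large $n$. This fails for all $T$ if $\gamma<k/2$, and for small $T$ if $\gamma=k/2$.

\subsection{Contact manifolds}
Assume that the $X_i$ span a contact distribution $\mathcal D$, so that $k=2$. Every vector field is congruent modulo $\mathcal D$ to a unique vector field whose flow preserves $\mathcal D$. Let $Z_l$ be the fields associated in this way with the brackets $[X_i,X_j]$. They are analytic and $\Gamma$-invariant, and they span $TM/\mathcal D$. Write $[Z_l,X_i]=\sum_jc_{li}^jX_j$ with the coefficients of least Euclidean norm. These are $\Gamma$-invariant, and they are analytic because $\mathcal D$ has constant rank. So (H1) holds. In particular, sums of eigenfunctions on a compact analytic contact manifold are observed from any set of positive measure with the constant $e^{C(1+\lambda)}$.

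\subsection{Nilpotent groups of step two}\label{sec:heis}
On such a group the brackets $[X_i,X_j]$ are central, and (H1) holds with $c_{li}^j=0$. Theorem~\ref{thm:thick} is then a Logvinenko-Sereda theorem.

On the Heisenberg group, take $X_1=\partial_x-\frac y2\partial_z$ and $X_2=\partial_y+\frac x2\partial_z$. The set $\omega_a=\{x^2+y^2>a^2\}$ is equidistributed. The function $e_\zeta=e^{i\zeta z-\zeta(x^2+y^2)/4}$ solves $Le_\zeta=\zeta e_\zeta$. By Plancherel's formula in $z$, the function $f_n=\int_n^{n+1}e_\zeta\,d\zeta$ satisfies
$$\|e^{-tL^\gamma}f_n\|^2_{\omega_a}\le e^{-na^2/2}\|f_n\|^2,\qquad\|e^{-TL^\gamma}f_n\|^2\ge e^{-2T(n+1)^\gamma}\|f_n\|^2.$$
So \eqref{obs} fails when $\gamma\le1$ and $a^2>4T$. In a given time, thickness therefore characterizes null-controllability from fixed sets exactly when $\gamma>1$.

\subsection{Heat equation in step two}
We deduce Corollary~\ref{cor:heat} from \eqref{master}. Let $v=e^{-TL}f$, normalized by $\|v\|=1$, and set $\ell=\log\|f\|\ge0$. Jensen's inequality for the spectral measure of $v$ gives
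$$e^{2\ell}=\|e^{TL}v\|^2\ge\exp\big(2T\|\sqrt Lv\|^2\big),$$
that is, $\|\sqrt Lv\|^2\le\ell/T$. We also have $\|e^{\sqrt L}v\|\le e^{\ell+1/(4T)}$, since $\sqrt\lambda-T\lambda\le1/(4T)$. Hence $1\le(e\|f\|)^{C/T}\|v\|_\omega$ for $T\le1$. It remains to raise this inequality to the power $\theta=T/(T+C)$.

\section{A Holmgren theorem for sequences of solutions}\label{sec:holm}

Quantitative forms of Holmgren's theorem go back to John \cite{John}. Sharp global versions are due to Lebeau \cite{Leb} and to Laurent and L\'eautaud \cite{LL19}, who propagate the smallness of low frequencies from one neighborhood to the next. Here we encode this smallness in a closed set, to which the qualitative argument of Bony \cite{Bony} applies without change. The test functions are the truncated analytic functions of Ehrenpreis and H\"ormander \cite[Section~8.4]{Hor}.

Fix positive integers $N_n\to\infty$. Borrowing Colombeau's vocabulary, we say that a numerical sequence $(z_n)$ is \emph{moderate} if $|z_n|\le C^{N_n}$ for some $C$, and \emph{negligible} if $|z_n|^{1/N_n}\to0$. Negligible sequences are stable under sums, positive powers and multiplication by moderate sequences.

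Let $\X$ be an analytic manifold of dimension $q$. We pair functions on $\X$ bilinearly, by means of a positive analytic density.

\begin{Def}[Test sequences]
A sequence $(\phi_n)$ of smooth functions on an open set $V\subset\X$ is admissible if, for every compact subset $K$ of an analytic chart in $V$,
$$\exists C>0,\ \forall n,\ \forall|\alpha|\le N_n,\quad\sup_K|\partial^\alpha\phi_n|\le C^{N_n}\alpha!.$$
It is a test sequence in $V$ if, in addition, all the $\phi_n$ are supported in one compact subset of $V$.
\end{Def}

This bound is preserved by analytic changes of variables. Indeed, the Taylor polynomial of degree $N_n$ of $\phi_n$ at a point of $K$ is bounded by $2^qC^{N_n}$ on the polydisc of radius $1/2$. One composes it with the change of variables and applies Cauchy's inequalities. By the Leibniz formula, sums and products of admissible sequences are admissible. We use two kinds of examples.

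First, holomorphic functions whose suprema on a fixed complex neighborhood are moderate form an admissible sequence, and so do their derivatives. This applies to band-limited functions, because the cutoffs \eqref{cutoff} on $\rr^q$ satisfy
\begin{equation}\label{PW}
\forall z\in\cc^q,\quad|\pi_\Lambda v(z)|\le\Lambda^{q/2}e^{q\Lambda|\operatorname{Im}z|}\|v\|_{L^2(\rr^q)}.
\end{equation}

Second, let $K$ be a compact subset of an open set $V\subset\rr^q$. Convolving a fixed cutoff function with $N+3$ mollifiers of width $c/N$, we get functions $0\le\chi_N\le1$, equal to $1$ near $K$ and supported in a fixed compact subset of $V$, such that
\begin{equation}\label{ehr}
|\nabla\chi_N|\le C,\qquad|\partial^\alpha\chi_N|\le(CN)^{|\alpha|}\quad\text{for }|\alpha|\le N+3.
\end{equation}
We call them \emph{Ehrenpreis cutoffs}. Since $N^{|\alpha|}\le e^{qN}\alpha!$, the sequence $(\chi_{N_n})$ and its derivatives of order at most three are admissible.

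\begin{Def}[Support of a sequence]
A sequence of distributions $(U_n)$ vanishes in an open set $V$ if $\langle U_n,\phi_n\rangle$ is negligible for every test sequence $(\phi_n)$ in $V$. Its support $S$ is the complement of the union of all such open sets.
\end{Def}

The set $S$ is closed, and $(U_n)$ vanishes in $\X\setminus S$. To see this, let $(\phi_n)$ be a test sequence in $\X\setminus S$. Cover the supports by finitely many compact sets $K_j$, each lying in a chart $V_j$ where $(U_n)$ vanishes. If $\chi_n^j$ are Ehrenpreis cutoffs of order $N_n$ for $K_j\subset V_j$, then
$$\phi_n=\sum_j\chi^j_n\prod_{i<j}(1-\chi_n^i)\,\phi_n,$$
and the $j$-th term is a test sequence in $V_j$.

\begin{thm}\label{thm:holm}
Let $P$ be a second-order differential operator with analytic coefficients on $\X$, with principal symbol $p$. Assume that $\|U_n\|_{L^2(\X)}$ is moderate and that $(PU_n)$ vanishes in $\X$. Let $S$ be the support of $(U_n)$. If $\psi$ is a real $C^2$ function and $\psi|_S$ has a local maximum at $x_0\in S$, then $p(x_0,d\psi(x_0))=0$.
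\end{thm}

\begin{proof}
Assume that $p(x_0,d\psi(x_0))\ne0$, and normalize $\psi(x_0)=0$. We show that $(U_n)$ vanishes near $x_0$, which contradicts $x_0\in S$.

\medskip
\noindent\textit{Step 1: Geometry.} In a chart, let $y_q$ be the Taylor polynomial of degree two of $\psi$ at $x_0$, minus $2|x-x_0|^2$. Complete it into analytic coordinates $y$ centered at $x_0$. There is $c>0$ such that, near the origin,
\begin{equation}\label{convex}
S\subset\{y_q\le-c|y|^2\}.
\end{equation}
Let $Q$ be the transpose of $P$. We regard it as an operator in the variables $(\sigma,y)\in\cc^{1+q}$, acting on $y$ only. The hyperplane $y_q=\sigma$ is non-characteristic at the origin. By Theorem~\ref{thm:CK}, there are $\eps,C>0$ with the following property. For every entire function $g(y)$, there is a holomorphic function $w$ on $\{|\sigma|<\eps,\ |y|<\eps\}$ such that
\begin{equation}\label{CK}
Qw=g,\qquad w=0\text{ and }\nabla_yw=0\text{ on }\{y_q=\sigma\},\qquad\sup|w|\le C\sup_{y\in\cc^q,\,|y|\le1}|g|.
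\end{equation}
We decrease $\eps$ so that the chart contains $\{|y|\le\eps\}$ and \eqref{convex} holds there. Fix $0<\eta<\min(\eps/8,c\eps^2/32)$. The compact set
$$K=\{y\in\rr^q:\ \eps/4\le|y|\le\eps/2,\ y_q\ge-2\eta\}$$
is then disjoint from $S$.

Let $\chi_n$ be Ehrenpreis cutoffs of order $N_n$, equal to $1$ for $|y|\le\eps/4$ and supported in $\{|y|\le\eps/2\}$. Let $0\le\theta_n\le1$ be functions on $\rr$ with the same bounds \eqref{ehr}, equal to $0$ on $(-\infty,-2\eta]$ and to $1$ on $[-\eta,\infty)$.

\medskip
\noindent\textit{Step 2: Frequency splitting.} Let $(\phi_n)$ be a test sequence in $\{|y|<\eta\}$. Fix $A\ge1$ and set $g_n=\pi_{AN_n}\phi_n$. By Plancherel's formula and $N!\le N^N$,
\begin{equation}\label{high}
\|\phi_n-g_n\|_{L^2(\rr^q)}\le(AN_n)^{-N_n}\sum_{i=1}^q\|\partial_i^{N_n}\phi_n\|_{L^2(\rr^q)}\le\Big(\frac{C_1}A\Big)^{N_n},
\end{equation}
where $C_1$ does not depend on $A$. Let $w_n$ solve \eqref{CK} with $g=g_n$. By \eqref{PW}, $\sup|w_n|$ is moderate. For real $|y|<\eps$, define
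$$v_n(y)=\int_{-\infty}^{y_q}\theta_n'(\sigma)w_n(\sigma,y)\,d\sigma=\int_0^\infty\theta_n'(y_q-t)\,w_n(y_q-t,y)\,dt.$$
The Cauchy conditions in \eqref{CK} show that no boundary term appears when the first integral is differentiated twice. Hence
$$Qv_n=\theta_n(y_q)g_n,\qquad v_n=0\ \text{ for }y_q\le-2\eta.$$
Differentiating under the second integral shows that $(v_n)$ and $(\nabla v_n)$ are admissible.

\medskip
\noindent\textit{Step 3: Duality.} Since $\chi_n\theta_n\phi_n=\phi_n$, we have
$$\phi_n=\chi_n\theta_n(\phi_n-g_n)+Q(\chi_nv_n)-[Q,\chi_n]v_n.$$
We pair this identity with $U_n$. The second term gives $\langle PU_n,\chi_nv_n\rangle$, which is negligible by assumption. The third term is a test sequence supported in $K\subset\X\setminus S$, so its contribution is negligible too. For the first term, we use \eqref{high} and the moderate growth of $\|U_n\|_{L^2}$. We obtain
$$\limsup_{n\to\infty}|\langle U_n,\phi_n\rangle|^{1/N_n}\le\frac{C_2}A,$$
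with $C_2$ independent of $A$. As $A$ is arbitrary, $(U_n)$ vanishes in $\{|y|<\eta\}$.
\end{proof}

\section{Proof of the spectral inequality from equidistributed sets}\label{sec:main}

Let $f$ belong to the domain of $e^{\sqrt L}$. It is smooth by \eqref{hypo}. With $\mathbb D$ the open unit disc of $\cc$, we set
\begin{equation}\label{defF}
U(s)=\cosh(s\sqrt L)f\quad(s\in\mathbb D),\qquad F_f(x)=\|U(\cdot,x)\|_{L^2(\mathbb D)}.
\end{equation}
The function $U$ is holomorphic in $s$, and it solves $\partial_s^2U=LU$ with $U(0)=f$ and $\partial_sU(0)=0$. The spectral theorem and the mean value property give, for any open set $\Omega\subset M$,
\begin{equation}\label{boundF}
\|F_f\|\le2\|e^{\sqrt L}f\|,\qquad\sup_{|s|\le3/4}\|U(s)\|_\Omega\le4\|F_f\|_\Omega.
\end{equation}

\subsection{Low frequencies}

\begin{Prop}\label{Prop:low}
Let $\Omega\subset M$ be open, connected and bounded, and let $B\subset\Omega$ be open and non-empty. Let $V\subset\Omega$ be an analytic chart, identified with an open subset of $\rr^d$, and let $(\chi_N)$ be Ehrenpreis cutoffs in $V$. There exists $C>0$ such that, for all integers $N\ge C$ and all $f$ in the domain of $e^{\sqrt L}$,
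$$\|\pi_N(\chi_Nf)\|_{L^2(\rr^d)}\le e^{CN}\|f\|_B+e^{-N}\|F_f\|_\Omega.$$
\end{Prop}

\begin{proof}
Otherwise, there are integers $N_n\ge n$ and functions $f_n$ such that $g_n=\pi_{N_n}(\chi_{N_n}f_n)$ satisfies
\begin{equation}\label{absurd}
\|g_n\|_{L^2(\rr^d)}=1,\qquad\|f_n\|_B\le e^{-nN_n},\qquad\|F_{f_n}\|_\Omega\le e^{N_n}.
\end{equation}
We use Section~\ref{sec:holm} with these integers $N_n$, on $\X=(-\frac12,\frac12)\times\Omega$ equipped with $ds\,dm$. Let $U_n$ be associated with $f_n$ by \eqref{defF}, and let $U_n^+=\un_{s>0}U_n$. By \eqref{boundF}, $\|U_n^+\|_{L^2(\X)}$ is moderate. The operator $P=\partial_s^2-L$ satisfies
$$PU_n^+=\delta_0'\otimes f_n,\qquad-p(s,x,\sigma,\xi)=\sigma^2+\sum_{i=1}^r\langle\xi,X_i(x)\rangle^2.$$
The support $S$ of the sequence $(U_n^+)$ is contained in $\{s\ge0\}$.

\medskip
\noindent\textit{Step 1: The set $S$ does not meet $\{0\}\times B$.} If $(\phi_n)$ is a test sequence in $(-\frac12,\frac12)\times B$, then
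$$|\langle PU_n^+,\phi_n\rangle|=\Big|\int_Bf_n\,\partial_s\phi_n(0,\cdot)\,dm\Big|\le C^{N_n}e^{-nN_n}.$$
So $(PU_n^+)$ vanishes in this open set, and Theorem~\ref{thm:holm} applies there. At a point of $S\cap(\{0\}\times B)$, the function $\psi=-s$ would attain its maximum over $S$. This is excluded, because $p(d\psi)=-1$.

\medskip
\noindent\textit{Step 2: The set $S$ does not meet $\X^+=(0,\frac12)\times\Omega$.} We have $PU_n^+=0$ in $\X^+$. By Theorem~\ref{thm:holm}, at any local maximum of $\psi|_S$ in $\X^+$,
$$\partial_s\psi=X_1\psi=\dots=X_r\psi=0.$$
The fields $\partial_s,X_1,\dots,X_r$ are bracket generating on the connected set $\X^+$. By Theorem~\ref{thm:bony}, $S\cap\X^+$ is empty or equal to $\X^+$. Since $S$ is closed, Step~1 rules out the second case.

\medskip
\noindent\textit{Step 3: Return to $s=0$.} Write $m=\mu(x)dx$ in $V$, and set $\phi_n=\mu^{-1}\chi_{N_n}\overline{g_n}$. By \eqref{PW} and \eqref{absurd}, this is a test sequence in $V$. The functions
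$$h_n(s)=\int_MU_n(s,x)\phi_n(x)\,dm(x)$$
are holomorphic in $\mathbb D$, and their suprema on $\{|s|\le3/4\}$ are moderate by \eqref{boundF}. Since $\pi_{N_n}$ is an orthogonal projection,
$$h_n(0)=(\chi_{N_n}f_n,g_n)_{L^2(\rr^d)}=1.$$
Let $\zeta_n$ be Ehrenpreis cutoffs of order $N_n$ for $[\frac18,\frac14]\subset(0,\frac12)$. The function $\overline{h_n(\bar s)}$ is holomorphic, so $\zeta_n(s)\overline{h_n(s)}\phi_n(x)$ is a test sequence in $\X^+$. By Step~2, its pairing with $U_n^+$ is negligible. This pairing equals $\int\zeta_n|h_n|^2ds$, so $\|h_n\|_{L^2(1/8,1/4)}$ is negligible. Cauchy's inequalities and Theorem~\ref{thm:ves} on the interval $(-\frac14,\frac14)$ give
$$|h_n(0)|\le C\|h_n\|_{L^2(1/8,1/4)}^\theta\sup_{|s|\le3/4}|h_n|^{1-\theta}.$$
Thus $h_n(0)$ is negligible, which contradicts $h_n(0)=1$.
\end{proof}

\subsection{High frequencies and end of the proof of Theorem~\ref{thm:main}}
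Let $\Omega$ and $B$ be as in Proposition~\ref{Prop:low}, and let $K\subset\Omega$ be compact. Cover $K$ by finitely many compact subsets of charts in $\Omega$, and take Ehrenpreis cutoffs $\chi_N$ for each of them. The subelliptic estimate \eqref{sub} and the bound $|\nabla\chi_N|\le C$ give
$$\|(1-\pi_N)(\chi_Nf)\|_{L^2(\rr^d)}\le N^{-\frac1k}\|\chi_Nf\|_{H^{1/k}}\le CN^{-\frac1k}\Big(\|f\|_\Omega+\sum_i\|X_if\|_\Omega\Big).$$
Together with Proposition~\ref{Prop:low}, this yields for $N\ge C$,
\begin{equation}\label{local}
\|f\|_K\le Ce^{CN}\|f\|_B+Ce^{-N}\|F_f\|_\Omega+CN^{-\frac1k}\Big(\|f\|_\Omega+\sum_i\|X_if\|_\Omega\Big).
\end{equation}

We now use the covering $M=\bigcup_\nu\kappa_\nu K$ of Section~\ref{sec:cover}. Fix $x_0\in K_0$, and cover $B(x_0,R)$ by finitely many balls $B_j$ of radius $\rho/2$. Let $\Omega$ be a ball containing $K$ and all the $B_j$. Each set $\kappa_\nu^{-1}\omega$ is $(\rho,R)$-equidistributed, so it contains some $B_j$. We apply \eqref{local} to $f\circ\kappa_\nu$ with $B=B_j$, take squares and sum over $\nu$. In view of \eqref{boundF}, there is $C_1\ge1$, depending on $\omega$ only through $(\rho,R)$, such that for all integers $N\ge C_1$,
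\begin{equation}\label{global}
\|f\|\le C_1e^{C_1N}\|f\|_\omega+C_1e^{-N}\|e^{\sqrt L}f\|+C_1N^{-\frac1k}\big(\|f\|+\|\sqrt Lf\|\big).
\end{equation}
Assume that $\|f\|=1$, and let $N$ be the least integer such that
$$N\ge C_1+\log\big(4C_1\|e^{\sqrt L}f\|\big)+\big(4C_1(1+\|\sqrt Lf\|)\big)^k.$$
Each of the last two terms in \eqref{global} is then at most $1/4$, and \eqref{master} follows. If moreover $f\in\E_\lambda$, then $\log\|e^{\sqrt L}f\|$ and $\|\sqrt Lf\|$ are at most $\sqrt\lambda$. This gives \eqref{SI}.

Finally, let $M$ be compact, let $\omega$ be open, and let $k'$ be the largest step on $M\setminus\omega$. The step is at most $k'$ on a neighborhood of this compact set. Choosing the charts in that neighborhood, we get \eqref{local} with $K=M\setminus\omega$, $B=\omega$, $\Omega=M$, and with $k'$ in place of $k$. Adding $\|f\|_\omega$ to both sides gives \eqref{global} with $k'$. The proof of Theorem~\ref{thm:main} is complete.

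\section{Proof of the spectral inequality from thick sets}\label{sec:thick}

\subsection{A Bernstein inequality}
Assume (H1), and denote by $(Y_l)$ the family formed by the $X_i$ and the $Z_l$. For a word $I=(i_1,\dots,i_j)$, we write $Y^I=Y_{i_1}\cdots Y_{i_j}$ and $|I|=j$. We call $I$ a $Z$-word if all its letters are among the $Z_l$.

The use of transverse fields with horizontal commutators comes from Tartakoff's work on global analyticity \cite{Tar}. The passage from Bernstein inequalities to thick sets goes back to Kovrijkine \cite{Kov}, see also \cite{ES}. What we need in addition is the following dependence on $\lambda$.

\begin{Prop}\label{Prop:bern}
There exists $C>0$ such that, for all $\lambda\ge0$, $f\in\E_\lambda$ and all words $I$,
$$\|Y^If\|\le\big(C(|I|+\tau^k)\big)^{|I|}\|f\|,\qquad\text{where }\tau=\sqrt{1+\lambda}.$$
\end{Prop}

\begin{proof}
Set $\|v\|_1=\|v\|+\max_i\|X_iv\|$. Fix an integer $n\ge1$ and let $\Lambda=C_0(n+\tau^k)$, where $C_0$ is large. The constants $C$ below do not depend on $n$, $\lambda$ or $C_0$. Taking suprema over $f\in\E_\lambda$ with $\|f\|\le1$ and over words with $|I|\le n$, we define
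$$a=\sup\Lambda^{-|I|}\|Y^If\|,\qquad b=\sup\Lambda^{-|I|}\|Y^If\|_1.$$
Let $b_Z$ be defined as $b$, with $Z$-words only. These numbers are finite, as one sees by summing \eqref{hypo} over the covering of Section~\ref{sec:cover}. For the same reason all $Y^If$ belong to $L^2(M)$. Since the metric is complete and the $Y_l$ are bounded, we may therefore integrate by parts. It suffices to prove that $a\le1$.

\medskip
\noindent\textit{Step 1: Commutators.} Let $W$ be $X_i$ or $X_i^*$. The Leibniz formula reads
\begin{equation}\label{leibniz}
[Y^I,W]=\sum_{\emptyset\ne J\subset I}W_J\,Y^{I\setminus J},\qquad W_J=[Y_{j_1},[\dots,[Y_{j_{|J|}},W]\dots]],
\end{equation}
where $J$ runs over the subwords of $I$. Each $W_J$ is a $\Gamma$-invariant operator of order at most one. Cauchy's inequalities on nested complex neighborhoods of $K_0$ bound its coefficients by $C^{|J|}|J|!$. Hence
\begin{equation}\label{W1}
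\|W_Jv\|\le C^{|J|}|J|!\,\big(\|v\|+\max_l\|Y_lv\|\big).
\end{equation}
If $J$ is a $Z$-word, then $W_J=c_0+\sum c_jX_j$ by (H1). Each bracket with a field $Z_l$ acts on $(c_0,\dots,c_r)$ as a first-order operator with invariant analytic coefficients. The $c_j$ and their first derivatives are thus bounded by $C^{|J|}|J|!$, and
\begin{equation}\label{W2}
\|W_Jv\|+\|W_J^*v\|\le C^{|J|}|J|!\,\|v\|_1.
\end{equation}
For $|I|\le n$ and $C_0$ large, we also have
\begin{equation}\label{geom}
\sum_{\emptyset\ne J\subset I}C^{|J|}|J|!\,\Lambda^{-|J|}\le\sum_{j\ge1}\Big(\frac{Cn}\Lambda\Big)^j\le\frac{2Cn}\Lambda.
\end{equation}

\medskip
\noindent\textit{Step 2: Energy estimates.} Let $f$ and $I$ be as in the definition of $a$, and let $v=Y^If$. Integration by parts gives
\begin{equation}\label{energy}
\sum_i\|X_iv\|^2=(Y^ILf,v)-\sum_i\big([Y^I,X_i]f,X_iv\big)-\sum_i\big([Y^I,X_i^*]X_if,v\big).
\end{equation}
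As $Lf\in\E_\lambda$ and $\|Lf\|\le\lambda$, the first term is bounded by $\lambda\Lambda^{2|I|}a^2$. From \eqref{leibniz}, \eqref{W1} and \eqref{geom} we get successively, for all $|I|\le n$,
$$\|[Y^I,X_i]f\|\le Cn\Lambda^{|I|}a,\qquad\|Y^IX_if\|\le\Lambda^{|I|}(b+Cna),$$
$$\|[Y^I,X_i^*]X_if\|\le Cn\Lambda^{|I|}(b+na).$$
Therefore $b^2\le C(\tau^2a^2+nab+n^2a^2)$, which gives
\begin{equation}\label{b}
b\le C(n+\tau)a.
\end{equation}
When $I$ is a $Z$-word, we use \eqref{W2} instead of \eqref{W1}. We obtain
$$\|[Y^I,X_i]f\|\le\frac{Cn}\Lambda\Lambda^{|I|}b_Z,\qquad\|Y^IX_if\|\le C\Lambda^{|I|}b_Z,$$
and, with $W=X_i^*$,
$$\big|\big([Y^I,X_i^*]X_if,v\big)\big|\le\sum_{\emptyset\ne J\subset I}\|Y^{I\setminus J}X_if\|\,\|W_J^*v\|\le\frac{Cn}\Lambda\Lambda^{2|I|}b_Z^2.$$
Now \eqref{energy} yields $b_Z^2\le C\tau^2a^2+Cn\Lambda^{-1}b_Z^2$. Since $n/\Lambda\le1/C_0$, we conclude for large $C_0$ that
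\begin{equation}\label{bZ}
b_Z\le C\tau a.
\end{equation}

\medskip
\noindent\textit{Step 3: Closing the estimate.} Let $1\le|I|\le n$. If $I$ is not a $Z$-word, write
$$Y^I=Y^{I_1}X_iY^{I_2}=X_iY^{I_1}Y^{I_2}+[Y^{I_1},X_i]Y^{I_2}.$$
By \eqref{leibniz}, \eqref{W1}, \eqref{geom} and \eqref{b},
\begin{equation}\label{case1}
\Lambda^{-|I|}\|Y^If\|\le\Lambda^{-1}(b+Cna)\le C(n+\tau)\Lambda^{-1}a.
\end{equation}
If $I$ is a $Z$-word, write $Y^If=Zv$, where $Z$ is its first letter. The operator $w\mapsto w\circ e^{tZ}-w$ is locally bounded on $L^2$, and it has norm $O(|t|)$ from $H^1$ to $L^2$. We interpolate, use \eqref{sub} and sum over the covering of Section~\ref{sec:cover}. This gives $\|w\circ e^{tZ}-w\|\le C|t|^{1/k}\|w\|_1$ for $|t|\le1$. We insert this bound, for $w=v$ and $w=Zv$, into the identity
$$Zv=\Lambda\big(v\circ e^{Z/\Lambda}-v\big)-\Lambda\int_0^{1/\Lambda}\big((Zv)\circ e^{tZ}-Zv\big)\,dt.$$
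With \eqref{bZ}, we find
\begin{equation}\label{case2}
\Lambda^{-|I|}\|Y^If\|\le C\Lambda^{-|I|-\frac1k}\big(\Lambda\|v\|_1+\|Zv\|_1\big)\le C\Lambda^{-\frac1k}b_Z\le C\tau\Lambda^{-\frac1k}a.
\end{equation}
For $C_0$ large, the right-hand sides of \eqref{case1} and \eqref{case2} are at most $a/2$. The empty word contributes at most $1$. Thus $a\le\max(1,a/2)$, and $a\le1$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:thick}}
Let $f\in\E_\lambda$ and $\tau=\sqrt{1+\lambda}$.

\medskip
\noindent\textit{Step 1: Analytic bounds.} We define an open set $M_0$ of full measure and a function $G_f\ge0$, satisfying $G_{f\circ\kappa}=G_f\circ\kappa$ for $\kappa\in\Gamma$, such that
\begin{equation}\label{G1}
\|G_f\|\le Ce^{\tau^k}\|f\|.
\end{equation}
Moreover, each point of $M_0$ will be the center of a coordinate ball $B$, independent of $f$ and $\lambda$, such that
\begin{equation}\label{G2}
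\forall\alpha\in\mathbb N^d,\quad\sup_{2B}|\partial^\alpha f|\le C^{|\alpha|+1}\alpha!\,\|G_f\|_{4B}.
\end{equation}

Under (H2), let $M_0$ be the set where the $X_i$ span the tangent space. Its complement is a proper analytic subset, so it has measure zero. Take $G_f=F_f$. Then \eqref{G1} follows from \eqref{boundF}. The operator $\partial_s^2-L$ is elliptic on $\rr\times M_0$, so \eqref{G2} follows from \eqref{boundF} and \eqref{MN}.

Under (H1), take $M_0=M$ and
$$G_f^2=\sum_I\Big(\frac{\eps^{|I|}}{|I|!}\Big)^2|Y^If|^2.$$
Since $(j+\tau^k)^j\le j!\,e^{j+\tau^k}$, Proposition~\ref{Prop:bern} gives \eqref{G1} for a small fixed $\eps>0$. The $Y_l$ span $TM$, so the Sobolev embedding yields
$$\sup_{3B}|Y^If|\le C\sum_{|J|\le d}\|Y^JY^If\|_{4B}\le C^{|I|+1}|I|!\,\|G_f\|_{4B}.$$
This implies \eqref{G2} by the result of Nelson recalled in Section~\ref{sec:analytic}.

\medskip
\noindent\textit{Step 2: Reduction to an equidistributed set.} Fix $x_0\in K_0$. Choose a compact subset of $M_0\cap B(x_0,R)$ of measure at least $(1-\delta/2)m(B(x_0,R))$, and cover it by finitely many balls $B_j$ satisfying \eqref{G2}. Each set $\kappa_\nu^{-1}\omega$ is $(\delta,R)$-thick. It therefore meets some $B_{j(\nu)}$ in a set of measure at least $\delta'$, where $\delta'>0$ depends only on $(\delta,R)$. Theorem~\ref{thm:ves} applied to $f\circ\kappa_\nu$ gives
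$$\|f\|_{\kappa_\nu B_{j(\nu)}}\le C\|f\|^\theta_{\omega\cap\kappa_\nu B_{j(\nu)}}\|G_f\|^{1-\theta}_{\kappa_\nu(4B_{j(\nu)})}.$$
There are finitely many balls $B_j$, so we can use the same $C$ and $\theta\in(0,1)$ for all $\nu$. Let $\omega'=\bigcup_\nu\kappa_\nu B_{j(\nu)}$. We take squares and sum over $\nu$. H\"older's inequality and \eqref{G1} give
$$\|f\|_{\omega'}\le C\|f\|_\omega^\theta\big(e^{\tau^k}\|f\|\big)^{1-\theta}.$$
The set $\omega'$ is equidistributed, with parameters depending only on $(\delta,R)$. By Theorem~\ref{thm:main}, $\|f\|\le e^{C\tau^k}\|f\|_{\omega'}$. Hence $\|f\|^\theta\le Ce^{C\tau^k}\|f\|_\omega^\theta$, which is \eqref{SI}.

\section{Proof of the null-controllability results}\label{sec:control}

We prove the three assertions of Theorem~\ref{thm:control} in turn.

\subsection{Sufficiency}
Let $\Pi_j=\un_{[0,j^2]}(L)$ for $j\ge1$. Theorem~\ref{thm:main} or Theorem~\ref{thm:thick} gives
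$$\forall t\in T-E,\quad\|\Pi_jf\|\le e^{C(1+j^k)}\|\Pi_jf\|_{\omega(T-t)}.$$
By the spectral theorem, $\|(1-\Pi_j)e^{-tL^\gamma}f\|\le e^{-tj^{2\gamma}}\|f\|$. We apply Theorem~\ref{thm:BEP} to the support $(\omega(T-t))_{t\in[0,T]}$, with $a=k$ and $b=2\gamma>a$. It gives \eqref{obs} and the bound on the cost. This proves $(i)$.

\subsection{Necessity}
As in \cite{BEP}, we test \eqref{obs} on the translates of a single solution. Fix $f\ne0$ and $x_0\in K_0$, and set $v(t)=e^{-(T-t)L^\gamma}f$. Applying \eqref{obs} to $f\circ\kappa^{-1}$, we obtain
$$\forall\kappa\in\Gamma,\quad\int_0^T\int_{\kappa^{-1}\omega(t)}|v|^2\,dm\,dt\ge c,\qquad c=C_T^{-2}\|v(0)\|^2>0.$$
The function $|v|^2$ is integrable on $(0,T)\times M$. Choose $R_0$ such that its integral outside $(0,T)\times B(x_0,R_0)$ is at most $c/2$. By absolute continuity of the integral, there is $\delta_0>0$ such that
$$\forall\kappa\in\Gamma,\quad\int_0^Tm\big(\kappa^{-1}\omega(t)\cap B(x_0,R_0)\big)\,dt\ge\delta_0.$$
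Let $R=R_0+\operatorname{diam}K_0$. Given $x\in M$, choose $\kappa$ with $\kappa^{-1}x\in K_0$. The ball $B(\kappa^{-1}x,R)$ contains $B(x_0,R_0)$, and its measure is bounded independently of $x$. Since $\kappa$ preserves ratios of measures, \eqref{integral} follows. This proves $(ii)$.

\subsection{Characterizations}
For a fixed set, \eqref{integral} is equivalent to thickness, so the first part of $(iii)$ follows from $(i)$ and $(ii)$. Let now $M$ be compact. The condition $\int_0^Tm(\omega(t))\,dt>0$ is necessary by $(ii)$. If it holds, there is $\delta>0$ such that $m(\omega(t))\ge\delta\,m(M)$ on a set of times of positive measure. These sets $\omega(t)$ are $(\delta,R)$-thick for $R>\operatorname{diam}M$, and $(i)$ applies.

\section{Appendix}\label{appendix}

\subsection{Covering by translates}\label{sec:cover}
Let $(x_\nu)$ be a maximal $1$-separated family in $M$, and choose $\kappa_\nu\in\Gamma$ with $x_\nu\in\kappa_\nu K_0$. If $K$ is the closed $1$-neighborhood of $K_0$, then $M=\bigcup_\nu\kappa_\nu K$. Every ball is isometric to a ball centered in $K_0$, so a ball of given radius contains a bounded number of points $x_\nu$. Hence, for any bounded set $\Omega$, the sets $\kappa_\nu\Omega$ have bounded overlap.

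Composition with $\kappa_\nu$ commutes with the invariant vector fields and with functions of $L$. It multiplies all $L^2$ norms by the same constant. A homogeneous inequality between local $L^2$ norms therefore holds with the same constant on every translate, and it can be summed over $\nu$.

\subsection{Subelliptic estimates}
Let $K$ be a compact subset of a chart in which the step is at most $k$. Rothschild and Stein \cite{RS} proved that, for smooth functions $v$ supported in $K$,
\begin{equation}\label{sub}
\|v\|_{H^{1/k}(\rr^d)}\le C\Big(\|v\|+\sum_i\|X_iv\|\Big).
\end{equation}
By iteration of H\"ormander's local regularity theorem \cite{Hor67}, for all open sets $V'\Subset V$ and all $s\ge0$, there are $C$ and $j_0$ such that
\begin{equation}\label{hypo}
\|v\|_{H^s(V')}\le C\sum_{j\le j_0}\|L^jv\|_V
\end{equation}
whenever the right-hand side is finite.

\subsection{Analytic Cauchy problems and invariant sets}

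\begin{thm}[Cauchy-Kovalevskaya, see {\cite[Theorem 9.4.5]{Hor}}]\label{thm:CK}
Let $Q$ be a second-order operator with holomorphic coefficients on a neighborhood $D$ of $0$ in $\cc^n$. Let $H$ be a hyperplane through $0$ which is non-characteristic at $0$. There are a neighborhood $D'$ of $0$ and $C>0$ such that, for every bounded holomorphic $g$ on $D$, the equation $Qw=g$ has a holomorphic solution on $D'$ with $w=0$ and $\nabla w=0$ on $H$, and $\sup_{D'}|w|\le C\sup_D|g|$.
\end{thm}

\begin{thm}[Bony \cite{Bony}, see also {\cite[Theorem 8.5.11]{Hor}}]\label{thm:bony}
Let $S$ be a closed subset of a connected manifold $\X$, and let $X$ be a smooth real vector field. Assume that $X\psi(x_0)=0$ whenever $\psi$ is a real $C^2$ function and $\psi|_S$ has a local maximum at $x_0\in S$. Then every integral curve of $X$ which meets $S$ lies in $S$. If this holds for each field of a bracket generating family, then $S=\emptyset$ or $S=\X$.
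\end{thm}

The last assertion follows from the first one and the Chow-Rashevskii theorem.

\subsection{Facts about analytic functions}\label{sec:analytic}
Let $V'\Subset V$ be open subsets of $\rr^q$. The solutions in $V$ of a given homogeneous linear elliptic equation with analytic coefficients satisfy \cite{MN}
\begin{equation}\label{MN}
\forall\alpha\in\mathbb N^q,\quad\sup_{V'}|\partial^\alpha U|\le C^{|\alpha|+1}\alpha!\,\|U\|_{L^2(V)}.
\end{equation}
Next, let finitely many analytic vector fields $Y_l$ span $\rr^q$ at each point of $V$. If $|Y^Ih|\le HA^{|I|}|I|!$ on $V$ for all words $I$, then $|\partial^\alpha h|\le HC^{|\alpha|+1}\alpha!$ on $V'$, where $C$ does not depend on $h$ or $H$; see Nelson \cite{Nel}.

\begin{thm}[Vessella \cite{Ves}, Apraiz-Escauriaza \cite{AE}]\label{thm:ves}
Let $B\subset\rr^q$ be a ball, and let $A,\eta>0$. There are $C>0$ and $\theta\in(0,1)$ with the following property. If $|\partial^\alpha h|\le HA^{|\alpha|}\alpha!$ on $2B$ for all $\alpha$, and if $E\subset B$ has measure at least $\eta$, then
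$$\sup_B|h|\le C\|h\|_{L^2(E)}^\theta H^{1-\theta}.$$
\end{thm}

\subsection{The Lebeau-Robbiano method for moving supports}
We use the following special case of \cite[Theorem 3.2]{BEP}. It is stated there on open subsets of Euclidean space. Only the measure space enters the statement, and $(M,m)$ is isomorphic to an open interval with the Lebesgue measure.

\begin{thm}[Beauchard-Egidi-Pravda-Starov \cite{BEP}]\label{thm:BEP}
Let $(e^{-tA})_{t\ge0}$ be a strongly continuous contraction semigroup on $L^2(M)$, let $(\Pi_j)_{j\ge1}$ be orthogonal projections, and let $(\omega(t))_{t\in[0,T]}$ be a moving control support. Let $c>0$, $0<a<b$, and let $E\subset[0,T]$ have positive measure. Assume that, for all $f$ and $j$,
$$\|\Pi_jf\|\le e^{c(1+j^a)}\|\Pi_jf\|_{\omega(t)}\quad(t\in E),\qquad\|(1-\Pi_j)e^{-tA}f\|\le e^{-tj^b}\|f\|\quad(t>0).$$
Then there is $C_1>0$ such that, for all $f$,
$$\|e^{-TA}f\|^2\le C_1\int_E\|e^{-tA}f\|^2_{\omega(t)}\,dt.$$
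If $E=[0,T]$ and $T$ is small, one may take $C_1=\exp(CT^{-\frac a{b-a}})$, with $C$ depending only on $a$, $b$ and $c$.
\end{thm}

\end{document}
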